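\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}

\numberwithin{equation}{section}

\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fq}{{\mathfrak q}}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sha}{Sha}

\begin{document}
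\title[Brauer--Manin obstructions on open and singular varieties]
{Effectivity of Brauer--Manin obstructions on open and singular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Brauer--Manin obstruction given by $n$-torsion classes,
for rational or for integral points, can be computed exactly on every
quasi-projective scheme over a number field.
\end{abstract}
\maketitle

\section{Introduction}
\label{sec.intro}

Let $k$ be a number field. By a \emph{variety} we mean any quasi-projective
$k$-scheme $X$, given by equations and inequations; it may be singular,
reducible, or disconnected. To show that $X$ has no rational point, or no
integral point, one first looks for a completion $k_v$ over which there is
none. When this fails, the next test is the one introduced by Manin
\cite{manin}. A subset $B$ of the Brauer group $\Br(X)$ determines the closed set
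$$X(\A_k)^B=\Big\{(x_v)\in X(\A_k)\ :\ \sum_v\inv_v\alpha(x_v)=0
\text{ for all }\alpha\in B\Big\},$$
which contains $X(k)$ by global reciprocity. For its use with integral
points see \cite{CTX}, \cite{KTint}.

Kresch and Tschinkel took up the problem of computing these sets, first for
geometrically rational surfaces \cite{KTeff}. In \cite[Thm.\ 1]{KT} they treat a
smooth projective surface whose geometric Picard group is torsion free and is
given by explicit generators. For each $n$ they compute a set lying between
$X(\A_k)^{\Br(X)}$ and $X(\A_k)^{\Br(X)[n]}$. This yields $X(\A_k)^{\Br(X)}$
whenever a bound for $\Br(X)/\Br(k)$ is available. Hassett, Kresch, and
Tschinkel \cite{HKT} obtained both the generators and the bound for $K3$
surfaces of degree $2$. The computability of geometric \'etale cohomology with
finite coefficients was established by Poonen, Testa, and van Luijk \cite{PTvL}
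and by Madore and Orgogozo \cite{MO}.

We compute $X(\A_k)^{\Br(X)[n]}$ itself, with no hypothesis on $X$. Call a subset
of $X(k_v)$ \emph{semi-algebraic} if it is given by a first-order formula in the
field $k_v$ with algebraic parameters (using real and imaginary parts if $v$ is
complex). A \emph{box} is a subset of $X(\A_k)$ defined by conditions
$x_v\in U_v$, with $U_v$ semi-algebraic, for $v$ in a finite set $S_0$ containing
the archimedean places. We allow the further condition that $x_v\in\cX(\cO_v)$
for all $v\notin S_0$, where $\cX$ is a given quasi-projective model of $X$; the
box is then called \emph{integral}.

\begin{theo}
\label{thm.main}
There is an algorithm which, given a number field $k$, a quasi-projective
$k$-scheme $X$, and a positive integer $n$,
\begin{itemize}
\item[(i)] decides, for any given box $U$, whether
$U\cap X(\A_k)^{\Br(X)[n]}$ is empty;
\item[(ii)] computes, for any given finite set $S$ of places, the image of
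$X(\A_k)^{\Br(X)[n]}$ in $\prod_{v\in S}X(k_v)$, as a finite union of products of
open and closed semi-algebraic sets.
\end{itemize}
\end{theo}

The boxes include $X(\A_k)$, the set of integral adelic points of any model, and
a basis of the adelic topology. So (i) covers the obstructions to the Hasse
principle, to the integral Hasse principle, and to strong approximation. The
algorithm uses searches which we prove to terminate. Its running time is
therefore bounded by a computable function of the input, but we give no
explicit bound.

The hardest hypothesis to remove is properness. In general $\Br(X)[n]$ is
infinite modulo constants, and one has to decide whether some twist of a certain
abelian cover $Y\to X$ has an adelic point orthogonal to finitely many given
classes. For proper $X$ only finitely many twists have adelic points. Otherwise
there may be infinitely many, ramified at arbitrarily large sets of primes, and
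local solubility depends on the power residue symbols among these primes. For
smooth $X$ this is the ramified descent problem of Harari, to which Demeio
\cite{Dem1} found a transcendental obstruction. We replace the infinitely many
twists by finitely many auxiliary varieties, each with a finite group of Brauer
classes.

To do so we parametrize twists by a quasi-trivial torus, an idea of Harpaz and
Wittenberg \cite{HW}. We then correct a twist by ramifying it at new primes, in
the tradition of Scholz, Reichardt, and Shafarevich (see \cite[Ch.\ IX]{NSW}).
The closest result of this kind is Demeio's fibration theorem over
quasi-trivial tori \cite{Dem2}. We need a statement valid for singular and
reducible varieties, and prove it directly.

For the whole Brauer group we obtain the following.

\begin{coro}
\label{cor.full}
Let $X$ be smooth and geometrically connected, with $H^1(X(\C),\Q)=0$, and let
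$X^c$ be a smooth projective compactification. Given a positive integer
annihilating $\Br(X^c)/\Br(k)$, one can compute $n$ with
$X(\A_k)^{\Br(X)}=X(\A_k)^{\Br(X)[n]}$, so that Theorem \ref{thm.main} applies to
$X(\A_k)^{\Br(X)}$. The required integer can itself be computed if
$H^2(X^c,\cO)=0$, or if $X^c$ is a $K3$ surface of degree $2$ given by its equation.
\end{coro}

For example, the integral Brauer--Manin obstruction is decidable on the
complement of any plane section of a smooth cubic surface.

In the generality of Theorem \ref{thm.main} one cannot go on to the whole
Brauer group. An algorithm for $X(\A_\Q)^{\Br(X)}$, even for smooth affine $X$,
would solve Hilbert's tenth problem over $\Q$ (Proposition \ref{prop.H10}), which
is undecidable according to the preprint \cite{OAI}. We do not settle whether
emptiness of $X(\A_k)^{\Br(X)}$ is decidable for all smooth projective $X$.

\section{Cohomology groups}
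\label{sec.cohomology}

Put $\Gamma=\Gal(\bar k/k)$ and fix $n$. A \emph{module} is a finite
$\Gamma$-module $M$ killed by $n$, and $M^D=\Hom(M,\mu_n)$. The Kummer map
$H^2(X,\mu_n)\to\Br(X)[n]$ is surjective, so we work with $H^2(X,\mu_n)$ and
write $X(\A_k)^B$ also for subsets $B$ of this group. In particular we may assume
that $X$ is reduced.

At a complex place, and at a real place if $n$ is odd, modules have no
cohomology in positive degree. Such a place contributes a factor $X(k_v)$ to
$X(\A_k)^{\Br(X)[n]}$, and we only need to test whether $U_v$ is empty. This is
possible because the first-order theory of each $k_v$ is decidable
\cite{cohen}. \emph{Until Section \ref{sec.full} these places are omitted from
all adelic spaces.} A finite set $S$ of places will always contain the remaining
archimedean places, the divisors of $n$, and the places where the modules under
consideration ramify. We let $\Gamma_S$ be the Galois group of the largest
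extension of $k$ unramified at the finite places outside $S$. For Poitou--Tate
duality we refer to \cite[Thm.\ I.4.10]{ADT}.

\begin{lemm}
\label{lem.galois}
Let $M$ be a module.
\begin{itemize}
\item[(i)] For any given $S$ one can list the finite group $H^1(\Gamma_S,M)$.
\item[(ii)] One can decide whether a given $2$-cocycle is trivial in $H^2(k,M)$.
\end{itemize}
\end{lemm}

\begin{proof}
By the Hermite--Minkowski theorem one can list the homomorphisms from
$\Gamma_S$ to any finite group. This gives (i).

For (ii), choose a finite Galois extension $K/k$ containing $\mu_n$, with group
$G$, such that $M$ and the cocycle come from $G$. Let $S$ contain the places
ramified in $K$, the places below a set of primes generating the class group of
$K$, and a place with Frobenius in each conjugacy class of $G$. An element of
$\Sha^1(\Gamma_S,M^D)$ restricts to zero over $K$, since $K$ has no nontrivial
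unramified abelian extension split above $S$. So it comes from $H^1(G,M^D)$ and
vanishes on all cyclic subgroups of $G$. It follows that
$\Sha^1(\Gamma_S,M^D)=\Sha^1(k,M^D)$. By duality,
$\Sha^2(\Gamma_S,M)\to\Sha^2(k,M)$ is bijective, and therefore
$H^2(\Gamma_S,M)\to H^2(k,M)$ is injective. The cocycle defines an extension of
$G$ by $M$, and it remains to test whether $\Gamma_S\to G$ lifts to this finite
group.
\end{proof}

On a variety over $k$ or $\bar k$, \'etale cohomology agrees with \v{C}ech
cohomology \cite{artin}. We present classes by \v{C}ech cocycles for finite-type
\'etale covers. These can be enumerated, and if two of them define the same
class, a search through refinements and cochains will confirm it. The next lemma
is \cite[Thm.\ 7.9]{PTvL} for smooth projective varieties; see also \cite{MO}.
Our proof follows the suggestion of Taelman in \cite[Rem.\ 7.11]{PTvL}.

\begin{lemm}
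\label{lem.etale}
Let $X$ be a variety and $M$ a module. One can compute the finite
$\Gamma$-module $H^i(X_{\bar k},M)$, a cocycle for each element, and the class
of any given cocycle. For an invariant element, one can compute a cocycle
representing its image under the Hochschild--Serre differential
$$d_2\colon H^i(X_{\bar k},M)^\Gamma\to H^2(k,H^{i-1}(X_{\bar k},M)).$$
\end{lemm}

\begin{proof}
Fix $\bar k\subset\C$. Semi-algebraic triangulation \cite{BPR} gives a finite
simplicial complex $\Delta$, embedded semi-algebraically in $X(\C)$ as a
deformation retract. By the comparison theorem
$H^i(X_{\bar k},M)=H^i(\Delta,M)$. Let $z$ be a cocycle for a cover
$V\to X_{\bar k}$. After enough barycentric subdivisions, the local
homeomorphism $V(\C)\to X(\C)$ has a continuous semi-algebraic section over the
closed star of each vertex, and we find such sections by search. Evaluating $z$
on them gives a simplicial cocycle which represents the class of $z$. We
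enumerate cocycles until all classes have appeared. The classes of their
conjugates give the Galois action.

Every cover of $X_{\bar k}$ is refined by one defined over $k$. The \v{C}ech
complex over $\bar k$ of such a cover is a complex of finite $\Gamma$-modules
mapping to $R\Gamma(X_{\bar k},M)$. Refine the cover until the conjugates of $z$
are cohomologous to $z$ in this complex. The differential $d_2$ of its
hypercohomology spectral sequence is then a finite computation, and by
functoriality it maps to the required class.
\end{proof}

\section{Local invariants}
\label{sec.local}

Let $Y\to X$ be a torsor under a module $M$; the case $M=0$ is allowed. For
$x\in X(k_v)$ we write $Y(x)\in H^1(k_v,M)$ for the class of the fiber. For
$\tau\in H^1(k,M)$ the twist $Y^\tau\to X$ is the torsor with class $[Y]-\tau$.
Thus $x$ lifts to $Y^\tau(k_v)$ if and only if $Y(x)=\tau_v$.

\begin{lemm}
\label{lem.local}
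Let $\beta\in H^2(X,\mu_n)$ and let $v$ be a place. The maps
$x\mapsto\inv_v\beta(x)$ and $x\mapsto Y(x)$ on $X(k_v)$ have finitely many
nonempty fibers. These are open and semi-algebraic, and one can compute them,
together with the corresponding values of the first map.
\end{lemm}

\begin{proof}
By Noetherian induction we stratify $X$ so that on each stratum the cover
defining $\beta$ is refined by a finite Galois cover. There the Brauer class of
$\beta$ is that of an explicit crossed product algebra $\mathcal A$. If $D$ is a
cyclic algebra over $k_v$ with invariant $-c$, then $\inv_v\beta(x)=c$ says that
$\mathcal A(x)\otimes D$ is a matrix algebra, a first-order condition. It is an
open condition, since $\beta-\beta(x)$ vanishes on the henselization of $X_{k_v}$
at $x$.

The equivalence relation $Y(x)=Y(x')$ is the image of the $k_v$-points of a
finite \'etale cover of $X\times X$. So it is open and semi-algebraic. It has
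finitely many classes. Each contains a point with algebraic coordinates, because
the algebraic numbers in $k_v$ form an elementary subfield. We enumerate such
points until their classes cover $X(k_v)$.
\end{proof}

Fix a stratification $X=\coprod X_j$ into smooth connected affine varieties.
Using effective resolution of singularities, fix smooth projective
compactifications $X_j^c$. Let $\Pi$ be the set of geometric connected
components of the disjoint union $\coprod Y|_{X_j}$. The group $M\rtimes\Gamma$
acts on $\Pi$. Adapting a term from \cite{LSS}, we call $Y$ \emph{pseudo-split}
if every element of $M\rtimes\Gamma$ has a fixed point in $\Pi$. Twisting $Y$ does
not change the resulting group of permutations, so it preserves this property.

\begin{lemm}
\label{lem.good}
Let $\cX$ be a model of $X$, and let $K/k$ be a finite Galois extension over
which the Galois actions on $M$ and $\Pi$ are trivial.
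\begin{itemize}
\item[(i)] If $Y$ is pseudo-split, one can compute $S$ such that, for
$v\notin S$, every unramified class in $H^1(k_v,M)$ equals $Y(x)$ for some
$x\in\cX(\cO_v)$.
\item[(ii)] If $Y$ is not pseudo-split and $Y^\tau(\A_k)\ne\emptyset$, then the
homomorphism $\Gal(\bar k/K)\to M$ obtained by restricting $\tau$ is not
surjective.
\end{itemize}
\end{lemm}

\begin{proof}
The Galois action on the components of $\coprod Y^\tau|_{X_j}$ is the action on
$\Pi$ through $\sigma\mapsto(-\tau(\sigma),\sigma)$. A smooth variety with a
$k_v$-point has a geometric component defined over $k_v$. Hence, by Chebotarev's
theorem, if $Y^\tau(\A_k)\neq\emptyset$ then every element in the image of
$\Gamma\to M\rtimes\Gal(K/k)$ has a fixed point. This proves (ii).

For (i), choose $S$ outside which the strata extend to smooth subschemes of
$\cX$, the torsor extends, and the elements of $\Pi$ have geometrically connected
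reductions. For $v\notin S$, the twist of $\coprod Y|_{X_j}$ by an unramified local
class has a smooth model over $\cO_v$, whose special fiber has a geometrically
irreducible connected component. The Betti numbers of this fiber do not depend
on the twist, and they are bounded explicitly in terms of the equations
\cite{katz}. By the trace formula and Deligne's estimates, the fiber has a
rational point once the residue field exceeds a computable size. Hensel's lemma
lifts this point.
\end{proof}

The next result is an effective form of Harari's formal lemma, extended to
arbitrary varieties. We use the following theorem of Harari
(\cite[Thm.\ 2.1.1]{harari}, \cite[\S13.4]{CTS}): a class in $\Br(X_j)$ which does
not extend to $X_j^c$ takes a nonzero value on $X_j(k_v)$ for infinitely many $v$.
The places in its proof come from Chebotarev's theorem and can be taken of degree
one, so $X_j$ need not be geometrically connected.

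\begin{prop}
\label{prop.finite}
Given a variety $X$, a box $U$, and generators of a finite subgroup
$B\subset H^2(X,\mu_n)$, one can decide whether $U\cap X(\A_k)^B$ is empty.
\end{prop}

\begin{proof}
Apply Lemma \ref{lem.good} with $M=0$. If $X$ is not pseudo-split then
$X(\A_k)=\emptyset$. Otherwise we compute $S\supset S_0$ and a model $\cX$ (the
given one, if $U$ is integral) with the following properties over the
$S$-integers. The generators $\beta_1,\dots,\beta_r$ of $B$ extend to $\cX$. Each
$X_j$ extends to a subscheme $\cX_j\subset\cX$, which is open and fiberwise dense
in a smooth projective model $\cX_j^c$ of $X_j^c$. Finally,
$\cX(\cO_v)\ne\emptyset$ for $v\notin S$. For $v\in S\smallsetminus S_0$ put
$U_v=\cX(\cO_v)$ if $U$ is integral, and $U_v=X(k_v)$ if not.

Let $\ev_v\colon X(k_v)\to(\Z/n\Z)^r$ be given by the invariants of the
$\beta_i$. It vanishes on $\cX(\cO_v)$ for $v\notin S$. By Lemma \ref{lem.local}
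we can compute the set
$$E=\sum_{v\in S}\ev_v(U_v).$$
For an integral box it remains to test whether $0\in E$.

Suppose that $U$ is not integral. Let $H$ be the subgroup generated by the values
of all $\ev_v$ with $v\notin S$. For $c\in(\Z/n\Z)^r$ consider the Brauer class
of $\beta_c=\sum c_i\beta_i$. If it extends from $X_j$ to $X_j^c$, then it is
unramified at every point of codimension $1$ of $\cX_j^c$. By purity
\cite{cesnavicius} it extends to $\cX_j^c$, so it vanishes on $X_j(k_v)$ for
$v\notin S$. If this happens for all $j$, then $c$ annihilates $H$. If not,
$\beta_c$ takes nonzero values at infinitely many places, by Harari's theorem.

We search simultaneously for extensions to all $X_j^c$ and for a nonzero value at
a place outside $S$. Exactly one search succeeds. This computes the annihilator
of $H$, hence $H$. The same dichotomy shows that $H$ does not change when $S$ is
enlarged. So $H$ is generated by values which occur at infinitely many places,
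and every element of $H$ is a sum of values at distinct places outside $S$.
Taking integral points at the other places, we see that
$U\cap X(\A_k)^B\ne\emptyset$ if and only if $E\cap H\ne\emptyset$.
\end{proof}

\section{Proof of Theorem \ref{thm.main}}
\label{sec.proof}

Proposition \ref{prop.finite} with $B=0$ settles the case $n=1$, so from now on
$n\ge2$. For a torsor $Y\to X$ under a module $M$ and a finite subgroup
$B\subset H^2(X,\mu_n)$, put
$$X(\A_k)^{Y,B}=\big\{(x_v)\in X(\A_k)^B\ :\ (Y(x_v))_v
\text{ comes from }H^1(k,M)\big\}.$$
This is the union of the images of the sets $Y^\tau(\A_k)^B$, for
$\tau\in H^1(k,M)$. Here and below we keep the same letter for the pullback of a
group of classes. The proof has four steps.

\medskip
\emph{Step 1.} (Lemma \ref{lem.components}) We reduce to geometrically connected
$X$. By Proposition \ref{prop.finite} we may also assume $X(\A_k)\neq\emptyset$.

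\medskip
\emph{Step 2.} (Proposition \ref{prop.generators}) We either find that
$X(\A_k)^{\Br(X)[n]}$ is empty, or compute $Y$ and $B$ such that
$$X(\A_k)^{\Br(X)[n]}=X(\A_k)^{Y,B}.$$

\medskip
\emph{Step 3.} (Proposition \ref{prop.descent}) For arbitrary $X$, $Y$, $B$, and
$U$ we decide whether $U\cap X(\A_k)^{Y,B}$ is empty. By induction on $|M|$ we may
assume that $Y$ is pseudo-split and that its monodromy at infinity generates $M$.
In that case Proposition \ref{prop.exist} reduces the question to finitely many
applications of Proposition \ref{prop.finite}. This proves (i).

\medskip
\emph{Step 4.} Membership in $X(\A_k)^{Y,B}$ depends on a component $x_v$ only
through $Y(x_v)$ and the values of $B$ at $x_v$. By Lemma \ref{lem.local} these
data partition $X(k_v)$ into finitely many computable open and closed
semi-algebraic sets. Applying (i) to each product of such sets over $v\in S$
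gives (ii).

\section{Generators of $\Br(X)[n]$}
\label{sec.generators}

\begin{lemm}
\label{lem.components}
The set $X(\A_k)^{\Br(X)[n]}$ is the union of the sets $Z(\A_k)^{\Br(Z)[n]}$,
where $Z$ runs over the connected components of $X$ which are geometrically
connected.
\end{lemm}

\begin{proof}
Let $(x_v)$ be orthogonal to $\Br(X)[n]$. Let $Z$ be a component containing
$x_v$ for some finite $v$, and let $L$ be the field of constants of $Z$. Each
$x_v$ lying on $Z$ selects one place of $L$ above $v$, of local degree one. Let
$w$ be a selected finite place. If some place $w'$ were not selected, a class in
$\Br(L)[n]$ with nonzero invariants exactly at $w$ and $w'$ would not be
orthogonal to $(x_v)$. So all places of $L$ are selected. This forces $L=k$ and
$x_v\in Z(k_v)$ for all $v$. The lemma follows, since $\Br(X)$ is the sum of the
Brauer groups of the components.
\end{proof}

The relation between algebraic Brauer classes and torsors in the next proof is
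the usual one of descent theory; compare \cite{HSk}, \cite{HSt}. We include the
argument because $X$ may be singular.

\begin{prop}
\label{prop.generators}
Let $X$ be geometrically connected, with $X(\A_k)\ne\emptyset$. One can either
establish that $X(\A_k)^{\Br(X)[n]}$ is empty, or compute a module $M$, an
$M$-torsor $Y\to X$, and a finite subgroup $B\subset H^2(X,\mu_n)$ with
$X(\A_k)^{\Br(X)[n]}=X(\A_k)^{Y,B}$.
\end{prop}

\begin{proof}
Let $M=H^1(X_{\bar k},\mu_n)^D$. This is the largest abelian quotient of
$\pi_1(X_{\bar k})$ killed by $n$. Let $u\in H^1(X_{\bar k},M)^\Gamma$ be the
tautological class, and put $e=d_2(u)\in H^2(k,M)$. By Lemmas \ref{lem.galois}
and \ref{lem.etale} we can decide whether $e=0$.

Suppose that $(x_v)\in X(\A_k)^{\Br(X)[n]}$. We claim that $e=0$. The class $e$
vanishes in $H^2(X,M)$, hence in its subgroup $H^2(\pi_1(X),M)$. On the level of
cochains write $e=da$ on $\pi_1(X)$. Pulling back by $x_v$ gives local cochains
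$a_v$ with $da_v=e_v$, so $e\in\Sha^2(k,M)$. Let $c$ be a cocycle representing an
element of $\Sha^1(k,M^D)$. The group $H^3(k,\mu_n)$ is detected at the real
places, so $c\cup e=dh$ for a cochain $h$ on $\Gamma$. Then $h+c\cup a$ is a
$2$-cocycle on $\pi_1(X)$, and defines a class in $H^2(X,\mu_n)$. Therefore
$$\sum_v\inv_v(h_v+c_v\cup a_v)=0.$$
Up to sign, the left side is by definition the Poitou--Tate pairing of $c$ and
$e$ (see \cite[\S I.4]{ADT}). That pairing is perfect, which proves the claim.

We may thus assume $e=0$. Then $u$ is the class of a torsor $Y\to X$, which we
find by search. The existence of local points shows that
$H^3(k,\mu_n)\to H^3(X,\mu_n)$ is injective. So the image of $H^2(X,\mu_n)$ in
$H^2(X_{\bar k},\mu_n)$ is the kernel of
$$d_2\colon H^2(X_{\bar k},\mu_n)^\Gamma\to H^2(k,M^D).$$
We compute this kernel by Lemmas \ref{lem.galois} and \ref{lem.etale}, search for
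a lift to $H^2(X,\mu_n)$ of each element, and let $B$ be generated by the lifts.

For $c\in H^1(k,M^D)$ the class $c\cup[Y]$ has image $\pm c$ in the term
$E_2^{1,1}=H^1(k,M^D)$ of the Hochschild--Serre spectral sequence. Hence
$H^2(X,\mu_n)$ is generated by $B$, the constant classes, and the classes
$c\cup[Y]$. For an adelic point, $Y(x_v)$ is unramified for almost all $v$. By the
Poitou--Tate sequence, $(x_v)$ is orthogonal to all $c\cup[Y]$ exactly when
$(Y(x_v))$ comes from $H^1(k,M)$.
\end{proof}

\section{Auxiliary primes}
\label{sec.primes}

In this section we modify a class in $H^1(k,M)$ so that it takes a simple form
at each of its ramified primes. Fix a finite Galois extension $K/k$, with group
$G$, which contains $\mu_{2n}$ and over which $M$ is constant. Fix $S$ containing
the places ramified in $K$, and a primitive $n$th root of unity $\zeta$. Let
$\omega\colon G\to(\Z/n\Z)^*$ be the cyclotomic character, and put
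$$I=\Hom(\mu_n,M).$$
Kummer theory gives $H^1(L,M)=L^*\otimes I$ for every field $L\supset K$. Let
$\Alt$ be the group of alternating bilinear forms $b\colon I\times I\to\Z/n\Z$
such that
\begin{equation}
\label{eq.alt}
b(\sigma s,\sigma t)=\omega(\sigma)^{-1}b(s,t)\qquad(\sigma\in G).
\end{equation}

For a prime $\fp$ of $K$ not above $S$ and a $\fp$-adic unit $a$, write the $n$th
power residue symbol as $\zeta^{[a/\fp]}$. Then
$[\sigma a/\sigma\fp]=\omega(\sigma)[a/\fp]$. Call $\fp$ \emph{good} if the place
$v$ below it is outside $S$ and splits completely in $K$. In that case
$k_v=K_\fp$. Given a uniformizer $\varpi$ and a unit $u$ with $[u/\fp]=1$, every
class in $H^1(k_v,M)$ can be written uniquely as
\begin{equation}
\label{eq.mf}
\varpi\otimes m+u\otimes f,\qquad m,f\in I.
\end{equation}
We call $(m,f)$ its \emph{coordinates} at $\fp$. The class is unramified if and
only if $m=0$. Changing $\varpi$ adds an arbitrary multiple of $m$ to $f$.

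Call $\pi\in\cO_K$ \emph{special} if it generates a good prime $\fp$ and is an
$n$th power at all places above $S$. As $K$ is totally imaginary, Hilbert
reciprocity gives
\begin{equation}
\label{eq.recip}
[a/\fp]=\sum_{\fq}v_\fq(a)\,[\pi/\fq]
\end{equation}
for every $a\in K^*$ prime to $\fp$, the sum being over the primes $\fq\neq\fp$
not above $S$. Following \cite{FIMR}, we call
$$\sum_{\sigma\ne1}[\sigma\pi/\fp]\,\sigma\in(\Z/n\Z)[G]$$
the \emph{spin} of $\pi$. We do not know how to prescribe the spin, but it will be
enough to keep it constant.

\begin{lemm}
\label{lem.spin}
There exist $\theta\in(\Z/n\Z)[G]$ and a finite set $F$ of places of $k$ with the
following property. For every finite set $R$ of primes of $K$ not above $S\cup F$
and every map $a\colon R\to\Z/n\Z$, infinitely many primes have a special
generator $\pi$ of spin $\theta$ with $[\pi/\fq]=a(\fq)$ for all $\fq\in R$.
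\end{lemm}

\begin{proof}
First disregard the spin. Choose $\alpha\in\cO_K$ close to $1$ at the primes above
$S$, with $[\alpha/\fq]=a(\fq)$ for $\fq\in R$. For a sufficiently large modulus
supported at all these primes, the ray class of $(\alpha)$ contains infinitely
many primes of degree one. They have special generators with the required
symbols.

Now suppose the lemma false. Running through the finitely many $\theta$, we can
then choose conditions $(R_\theta,a_\theta)$, with the $R_\theta$ pairwise
disjoint, such that only finitely many primes have a special generator of spin
$\theta$ satisfying $(R_\theta,a_\theta)$. The union of these conditions is
satisfied for only finitely many primes. This contradicts the first paragraph.
\end{proof}

\begin{prop}
\label{prop.correct}
Let $\Lambda$ be a generating set of the group $I$, and let $F$ be as in Lemma
\ref{lem.spin}. Let $\fp_1,\dots,\fp_r$ be good primes above distinct places
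$v_1,\dots,v_r\notin F$. Let $\xi\in H^1(k,M)$ be unramified outside
$S\cup\{v_1,\dots,v_r\}$, with coordinates $(m_i,f_i)$ at $\fp_i$. Assume that
\begin{equation}
\label{eq.hyp}
\sum_{i=1}^r b(m_i,f_i)=0\qquad\text{for all }b\in\Alt.
\end{equation}
Then there exist good primes $\fp_{r+1},\dots,\fp_N$ above distinct new places
$v_{r+1},\dots,v_N$, elements $m_{r+1},\dots,m_N\in\Lambda$, and a class
$\xi'\in H^1(k,M)$ such that:
\begin{itemize}
\item[(i)] $\xi'_v=\xi_v$ for $v\in S$;
\item[(ii)] $\xi'$ is unramified outside $S\cup\{v_1,\dots,v_N\}$;
\item[(iii)] for $1\le i\le N$ we have $\xi'_{v_i}=\varpi_i\otimes m_i$ for some
uniformizer $\varpi_i$ at $\fp_i$.
\end{itemize}
\end{prop}

\begin{proof}
Take $N=r+3n|\Lambda|$. Divide the new indices into $3n$ blocks, and in each block
let $m_j$ run through $\Lambda$. We will choose special elements $\pi_j$ of spin
$\theta$, put $\fp_j=(\pi_j)$, and set
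$$\xi'=\xi+\sum_{j>r}\eta_j,\qquad\eta_j=\Cor_{K/k}(\pi_j\otimes m_j).$$
By Lemma \ref{lem.spin} we can choose the $\pi_j$ one after another, above new
places outside $F$, so that the symbols
$$a_{ij\sigma}=[\pi_j/\sigma\fp_i]\qquad(i<j,\ j>r,\ \sigma\in G)$$
take any values fixed in advance. Properties (i) and (ii) hold for every such
choice, and the first coordinate of $\xi'$ at $\fp_i$ is $m_i$.

We compute the second coordinates, using $\pi_j$ as uniformizer at $\fp_j$ for
$j>r$. The restriction of $\eta_j$ to $K$ is $\sum_\sigma\sigma\pi_j\otimes\sigma m_j$.
So $\eta_j$ contributes $\theta m_j$ at $\fp_j$, and at $\fp_i$ with $i<j$ it
contributes
$$\sum_\sigma[\sigma\pi_j/\fp_i]\,\sigma m_j
=\sum_\sigma a_{ij\sigma}\,\omega(\sigma)^{-1}\sigma^{-1}m_j.$$
The restriction to $K$ of $\xi+\sum_{r<i<j}\eta_i$ is $G$-invariant, so its
valuation at $\sigma\fp_i$ is $\sigma m_i$ for $i<j$. By \eqref{eq.recip} this class
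contributes $\sum_{i<j}\sum_\sigma a_{ij\sigma}\,\sigma m_i$ at $\fp_j$.

Put $f_j=\theta m_j$ for $j>r$. In the $\Z/n\Z$-module
$V=\bigoplus_{i=1}^N I/\langle m_i\rangle$, the vector of second coordinates of
$\xi'$ is therefore
$$(f_i)_i+\sum a_{ij\sigma}\,e_{ij\sigma},$$
where $e_{ij\sigma}$ has entry $\omega(\sigma)^{-1}\sigma^{-1}m_j$ in position $i$,
entry $\sigma m_i$ in position $j$, and zero elsewhere. Property (iii) says that
this vector vanishes. So we must show that $(f_i)$ lies in the span of the
$e_{ij\sigma}$. Equivalently, we must show that a linear form $\lambda=(\lambda_i)$
on $V$ which kills all $e_{ij\sigma}$ also kills $(f_i)$.

Regard $\lambda_i$ as a linear form on $I$ with $\lambda_i(m_i)=0$. For a pair
$x=(\sigma,i)$ put
$$m_x=\sigma m_i,\qquad\lambda_x=\omega(\sigma)^{-1}\lambda_i\circ\sigma^{-1},$$
and say that $x$ lies in a block if $i$ does. The hypothesis on $\lambda$ becomes
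\begin{equation}
\label{eq.skew}
\lambda_x(m_y)=-\lambda_y(m_x)
\end{equation}
whenever $x$ and $y$ have different indices, not both $\le r$.

Fix a block. The $m_y$ with $y$ in this block generate $I$. By \eqref{eq.skew},
any linear relation among the $m_x$ with $x$ outside the block is also satisfied
by the $\lambda_x$. These $m_x$ generate $I$, so there is a unique bilinear form
$b$ with $\lambda_x=b(m_x,\cdot)$ for all $x$ outside the block. The forms
obtained from two blocks coincide, as one sees on a third block. Hence
$\lambda_x=b(m_x,\cdot)$ for all $x$.

Applied to two different blocks, \eqref{eq.skew} shows that $b$ is
skew-symmetric. As $b(m_i,m_i)=0$ on a set of generators, $b$ is alternating. The
definition of $\lambda_x$ gives \eqref{eq.alt}. So $b\in\Alt$, and by \eqref{eq.hyp}
\[
\sum_{i=1}^N\lambda_i(f_i)=\sum_{i=1}^r b(m_i,f_i)
+3n\sum_{\gamma\in\Lambda}b(\gamma,\theta\gamma)=0.\qedhere
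\]
\end{proof}

\section{Twists with adelic points}
\label{sec.twists}

Let $Y\to X$ be a torsor under a module $M$, and let $I=\Hom(\mu_n,M)$. We call
$\gamma\in I$ a \emph{local monodromy} of $Y$ if there exist a smooth connected
affine curve $C$ over $\bar k$, a function $t\in\cO(C)$ whose divisor is a single
reduced point $c$, and a morphism $g\colon C\smallsetminus\{c\}\to X_{\bar k}$, such
that $g^*[Y]=t\otimes\gamma$. Here $t\otimes\gamma$ is the image under $\gamma$ of
the Kummer class of $t$. Such data can be enumerated. The set of local
monodromies is stable under $\Gamma$ and is unchanged by twisting $Y$.

Let $Q$ be the quasi-trivial torus whose cocharacter group is the permutation
module $\Z[I]$, with basis $(e_s)_{s\in I}$. The map $\rho\colon\Z[I]\to I$,
$e_s\mapsto s$, induces a homomorphism from $P=Q[n]=\mu_n\otimes\Z[I]$ to $M$. Let
$\kappa\in H^1(Q,P)$ be the class of the $n$th power map $Q\to Q$, and let
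$\delta\in H^1(Q,M)$ be its image. By Hilbert's Theorem 90, evaluation of $\kappa$
maps $Q(k)$ onto $H^1(k,P)$.

\begin{prop}
\label{prop.exist}
Assume that $Y$ is pseudo-split, and that a set $\Lambda$ of local monodromies
generating $I$ is given. Let $B\subset H^2(X,\mu_n)$ be a finite subgroup. One can
compute a finite subgroup $B_Q\subset H^2(Q,\mu_n)$ with the following property.
Suppose that
$$(x_v)\in X(\A_k)^B,\qquad(q_v)\in Q(\A_k)^{B_Q},\qquad
Y(x_v)=\delta(q_v)\ \text{ for all }v.$$
Then for every finite set $S_0$ of places there exists
$(x'_v)\in X(\A_k)^{Y,B}$ with $x'_v=x_v$ for $v\in S_0$.
\end{prop}

\begin{proof}
\emph{The group $B_Q$.}
For each $\gamma\in\Lambda$ fix data $(C,c,t,g)$. An affine curve over $\bar k$ has
trivial $H^2$, so $g^*B$ vanishes over $\bar k$. By search we find a finite Galois
extension $K/k$, as in Section \ref{sec.primes}, over which these data are
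defined and the equalities
\begin{equation}
\label{eq.arc}
g^*[Y]=t\otimes\gamma,\qquad g^*B=0
\end{equation}
hold. We use the notation of that section.

For $b\in\Alt$ let $H_b$ be the group generated by a central copy of $\mu_n$ and
further copies $\mu_n^{(s)}$, for $s\in I$, subject to the condition that
$\zeta\in\mu_n^{(s)}$ and $\zeta\in\mu_n^{(s')}$ have commutator $\zeta^{b(s,s')}$.
If $I$ is given any total order, this is the central extension
$$1\to\mu_n\to H_b\to P\to1$$
defined by the bilinear cocycle $\sum_{s>s'}b(s,s')z_sz'_{s'}$, in the coordinates
on $P$ given by $\zeta$. By \eqref{eq.alt} the presentation is preserved when
$\sigma\in\Gamma$ sends $z\in\mu_n^{(s)}$ to $\sigma z\in\mu_n^{(\sigma s)}$. So this
is a central extension of finite $k$-groups, constant over $K$. Let
$\beta_b\in H^2(Q,\mu_n)$ be the coboundary of $\kappa$.

Let $\fp$ be a good prime above $v$, and let $q\in Q(k_v)=(K_\fp^*)^I$ have
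components $\varpi^{a_s}u^{c_s}$ modulo $n$th powers. The coordinates
\eqref{eq.mf} of $\delta(q)$ are $m=\sum a_ss$ and $f=\sum c_ss$. The cocycle above
expresses $\beta_b(q)$ as a sum of Hilbert symbols. As $-1$ is an $n$th power in
$K$, the formula for the tame symbol gives
\begin{equation}
\label{eq.inv}
\inv_v\beta_b(q)=\pm\frac1n\sum_{s>s'}b(s,s')(a_sc_{s'}-a_{s'}c_s)
=\pm\frac1n\,b(m,f),
\end{equation}
with a sign depending only on conventions.

Let $B_Q$ be generated by the $\beta_b$, for $b\in\Alt$, and the classes
$\chi\cup\kappa$, for $\chi\in H^1(G,P^D)$. The value of any of these at
$q\in Q(k_v)$ depends only on $\kappa(q)$. It is zero if $v$ is finite, unramified
in $K$, and $\kappa(q)$ is unramified.

\smallskip
\emph{The set $S$.}
Let $(x_v)$, $(q_v)$, and $S_0$ be given. Choose a model $\cX$ and a set
$S\supset S_0$, containing the places ramified in $K$, such that for $v\notin S$:
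\begin{itemize}
\item[(a)] $x_v\in\cX(\cO_v)$, the group $B$ vanishes on $\cX(\cO_v)$, and
$\kappa(q_v)$ is unramified;
\item[(b)] the conclusion of Lemma \ref{lem.good}(i) holds;
\item[(c)] for each of our curves and each prime $\fp$ of $K$ above $v$, every
uniformizer of $K_\fp$ is a value of $t$ on $C(K_\fp)$.
\end{itemize}
Condition (c) holds for almost all $v$ by Hensel's lemma, since $t$ is \'etale at
$c$. Let $F$ be given by Lemma \ref{lem.spin} for this $S$.

\smallskip
\emph{A first global class.}
Consider the finite group $D=H^1(\Gamma_S,P^D)$ and its subgroup
$D_0=H^1(G,P^D)$. By (a) and the hypothesis on $(q_v)$, the character
$$\phi(\chi)=\sum_{v\in S}\inv_v(\chi\cup\kappa(q_v))$$
of $D$ vanishes on $D_0$. For a good prime $\fp$ and $\nu\in\Z[I]$, pairing with the
local class $\varpi\otimes\nu\in H^1(K_\fp,P)$ gives the character
$$\phi_{\fp,\nu}(\chi)=\pm\tfrac1n\langle\chi(\mathrm{Frob}_\fp),\nu\rangle.$$
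We allow only $\nu$ with $\rho(\nu)\in\Lambda\cup\{0\}$; these generate $\Z[I]$. By
Chebotarev's theorem, the common kernel of the allowed characters consists of
the classes which vanish over $K$, so it is $D_0$. By the same theorem, each of
these characters arises from infinitely many $\fp$. We can therefore write
$$\phi+\sum_{i=1}^r\phi_{\fp_i,\nu_i}=0,$$
with good primes $\fp_i$ above distinct places $v_i\notin F$.

By the Poitou--Tate sequence there is a class in $H^1(k,P)$ which equals
$\kappa(q_v)$ at each $v\in S$, equals $\varpi\otimes\nu_i$ modulo unramified classes
at $v_i$, and is unramified elsewhere. Write it as $\kappa(q)$ with $q\in Q(k)$, and
put $\xi=\delta(q)$. Then $\xi_v=Y(x_v)$ for $v\in S$, and the coordinates
$(m_i,f_i)$ of $\xi$ at $\fp_i$ satisfy $m_i\in\Lambda\cup\{0\}$. For $b\in\Alt$,
global reciprocity and (a) give
$$\sum_{i=1}^r\inv_{v_i}\beta_b(q)=-\sum_{v\in S}\inv_v\beta_b(q)
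=-\sum_{v}\inv_v\beta_b(q_v)=0.$$
By \eqref{eq.inv} this is condition \eqref{eq.hyp}.

\smallskip
\emph{The adelic point.}
Let $\xi'$ be the class given by Proposition \ref{prop.correct}. For $v\in S$ put
$x'_v=x_v$. If $v\notin S$ and $\xi'_v$ is unramified, use (b) to choose
$x'_v\in\cX(\cO_v)$ with $Y(x'_v)=\xi'_v$. At each remaining place we have
$k_v=K_\fp$ and $\xi'_v=\varpi\otimes\gamma$, for some $\gamma\in\Lambda$ and some
uniformizer $\varpi$. By (c), the curve attached to $\gamma$ has a $K_\fp$-point $z$
with $t(z)=\varpi$, and we put $x'_v=g(z)$.

The point $(x'_v)$ is adelic, and by \eqref{eq.arc} we have $Y(x'_v)=\xi'_v$ for all
$v$. By (a) and \eqref{eq.arc}, the group $B$ vanishes at both $x_v$ and $x'_v$ for
$v\notin S$. So $(x'_v)$ is orthogonal to $B$.
\end{proof}

Lemma \ref{lem.spin} is not effective. It enters only the proof of existence just
given, and the algorithm never needs $\theta$ or $F$.

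\begin{prop}
\label{prop.descent}
Given a variety $X$, a torsor $Y\to X$ under a module $M$, a finite subgroup
$B\subset H^2(X,\mu_n)$, and a box $U$, one can decide whether
$U\cap X(\A_k)^{Y,B}$ is empty.
\end{prop}

\begin{proof}
The preimage of a box under a finite morphism is a box, after enlarging $S_0$.
So for any one $\tau$, Proposition \ref{prop.finite} decides whether
$Y^\tau(\A_k)^B$ has a point above $U$. If $U$ is integral, choose $S\supset S_0$
outside which $Y$ extends to a torsor over the model. Only
$\tau\in H^1(\Gamma_S,M)$ can occur, and we test each of them.

Now let $U$ be nonintegral. We use induction on $|M|$, the case $M=0$ being
Proposition \ref{prop.finite}. We first show that one can arrive effectively at
one of two situations.
\begin{itemize}
\item[(A)] We have a set $S$ such that, whenever $Y^\tau(\A_k)\ne\emptyset$, the
image of $\tau$ in $H^1(k,M/M')$ is unramified outside $S$ for some submodule
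$M'\subsetneq M$.
\item[(B)] The torsor $Y$ is pseudo-split, and we have local monodromies which
generate $I$.
\end{itemize}
If $Y$ is not pseudo-split, Lemma \ref{lem.good}(ii) gives (A): take for $M'$ the
image of $\Gal(\bar k/K)$ under $\tau$, and let $S$ contain the places ramified
in $K$.

If $Y$ is pseudo-split, we run two searches. One looks for local monodromies
generating $I$. The other looks for a submodule $M'\subsetneq M$ and extensions of
the torsors $(Y/M')|_{X_j}$ to all the $X_j^c$. To see that one of them succeeds,
let $M'$ be generated by the images of all local monodromies. If $M'=M$, the first
search succeeds. In any case, the inertia homomorphism $\mu_n\to M$ along a
geometric boundary divisor of $X_j^c$ is a local monodromy. Indeed, we may take
for $C$ a small \'etale neighborhood on a curve meeting the divisor transversally
at a general point. So $Y/M'$ is unramified along all these divisors, and it
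extends to $X_j^c$ by Zariski--Nagata purity. Thus the second search succeeds if
$M'\ne M$. Its success gives (A), with any $S$ outside which the extended torsors
spread out over projective models of the $X_j^c$.

\smallskip
\emph{Situation (A).}
List the submodules $M'\subsetneq M$ and the classes in $H^1(\Gamma_S,M/M')$. By
Lemma \ref{lem.galois}(ii), applied to the coboundary in $H^2(k,M')$, we decide
which of these classes lift to $H^1(k,M)$. For each one that does, we find a lift
$\tau_0$ by search. The other lifts differ from $\tau_0$ by the image of
$H^1(k,M')$. The corresponding varieties $Y^\tau$ are exactly the twists of the
$M'$-torsor
$$Y^{\tau_0}\to Y^{\tau_0}/M'.$$
We apply the induction hypothesis to these finitely many torsors, with the
pullbacks of $B$ and $U$.

\smallskip
\emph{Situation (B).}
Write $Q=R_{E/k}\G_m$, with $E$ an \'etale $k$-algebra. Choose $S$ such that the
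ring of $S$-integers of $E$ has trivial class group. Then $Q(k)$ maps onto
$\bigoplus_{v\notin S}Q(k_v)/Q(\cO_v)$. For $v\notin S$, a class in $H^1(k_v,M)$ is
determined modulo unramified classes by its restriction to inertia, which is an
element $s\in I$ fixed by the decomposition group. The cocharacter $e_s$ is then
defined over $k_v$, and $\delta(e_s(\varpi))$ has the same restriction. Hence
$$H^1(k,M)=H^1(\Gamma_S,M)+\delta(Q(k)).$$

For each $\tau_0\in H^1(\Gamma_S,M)$, let $W_{\tau_0}\to X\times Q$ be the $M$-torsor
with class $[Y]-\tau_0-\delta$, and let $B_{Q,\tau_0}$ be the group which
Proposition \ref{prop.exist} attaches to $Y^{\tau_0}$. We claim that
$U\cap X(\A_k)^{Y,B}\ne\emptyset$ if and only if, for some $\tau_0$, the set
$$W_{\tau_0}(\A_k)^{B+B_{Q,\tau_0}}$$
has a point above $U$. If $(x_v)\in U\cap X(\A_k)^{B}$ and $(Y(x_v))$ comes from
$\tau_0+\delta(q)$ with $q\in Q(k)$, then $(x_v,q)$ lifts to such a point. The
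converse is Proposition \ref{prop.exist}, because
$X(\A_k)^{Y^{\tau_0},B}=X(\A_k)^{Y,B}$ and $U$ imposes conditions only at $S_0$.
The preimage of $U$ in $W_{\tau_0}(\A_k)$ is a box, so Proposition
\ref{prop.finite} decides the condition in the claim.
\end{proof}

\section{The full Brauer group}
\label{sec.full}

Adelic spaces now include all places again.

\begin{proof}[Proof of Corollary \ref{cor.full}]
By birational invariance of $\Br(X^c)$ we may assume that $X^c\smallsetminus X$ is
a strict normal crossing divisor. We first compute an integer annihilating
$\Br(X)/\Br(X^c)$. For this we may replace $k$ by an explicit finite extension, by
restriction and corestriction. So assume that the boundary components
$D_1,\dots,D_r$ are geometrically irreducible. Let $D_i^\circ$ be the complement in
$D_i$ of the other components. A class $\alpha\in\Br(X)$ has residues
$\partial_i\alpha\in H^1(D_i^\circ,\Q/\Z)$, and it extends to $X^c$ when they all
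vanish.

We bound $H^1((D_i^\circ)_{\bar k},\Q/\Z)^\Gamma$ by the argument of Katz and Lang
\cite{KL}. Take a place where $D_i$ and its boundary have good reduction, with
residue field $\F_q$. For $\ell\nmid q$, the $\ell$-primary part of this group is
dual to a quotient of the Frobenius coinvariants of
$H_1(D_i^\circ(\C),\Z)\otimes\Z_\ell$. The torsion in $H_1(D_i^\circ(\C),\Z)$ is
computable. Modulo torsion we obtain the Tate module of the semi-abelian Albanese
variety $J$ of the reduction, whose coinvariants have order dividing
$|J(\F_q)|\le(q+1)^{b_1(D_i^\circ)}$. Two places with different residue
characteristics give the bound. Thus, after multiplying $\alpha$ by a computable
integer, we may assume that each $\partial_i\alpha$ is a constant
$\chi_i\in H^1(k,\Q/\Z)$.

Since $H^1(X(\C),\Q)=0$, the classes of the $D_i$ in $H^2(X^c(\C),\Q)$ are linearly
independent. Among complete intersections of very ample divisors we can therefore
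find smooth geometrically connected curves $C_1,\dots,C_r$, transversal to the
boundary, with $d=\det(C_j\cdot D_i)\ne0$. The reciprocity law for residues on
$C_j$ gives $\sum_i(C_j\cdot D_i)\chi_i=0$. Hence $d\alpha\in\Br(X^c)$.

Together with the given integer, this yields an $n$ annihilating
$\Br(X)/\Br(k)$ over the original field. We may assume $X(\A_k)\neq\emptyset$. Let
$\alpha\in\Br(X)$, and let $n\alpha$ be the image of $a\in\Br(k)$. Evaluation at
real points shows that $a$ is divisible by $n$ at each real place. The group
$\Br(k)$ maps onto the sum of the Brauer groups of the real completions, with
divisible kernel. So $a=na'$ for some $a'\in\Br(k)$, and $\alpha-a'\in\Br(X)[n]$.
This proves the first assertion.

If $H^2(X^c,\cO)=0$, then $\Br(X^c_{\bar k})$ is the torsion subgroup of
$H^3(X^c(\C),\Z)$, and $\Pic(X^c_{\bar k})\cong H^2(X^c(\C),\Z)$. Both groups are
computable. The kernel of $\Br(X^c)/\Br(k)\to\Br(X^c_{\bar k})$ embeds in
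$H^1(k,\Pic(X^c_{\bar k}))$. By Minkowski's lemma on finite subgroups of
$\GL_{b_2}(\Z)$, the last group is killed by
$|\GL_{b_2}(\F_3)|\cdot|\Pic(X^c_{\bar k})_{\mathrm{tors}}|$. For $K3$ surfaces of
degree $2$, an effective bound on $|\Br(X^c)/\Br(k)|$ is the main result of
\cite{HKT}.
\end{proof}

The last statement is a consequence of very strong approximation for
subvarieties of tori, which is known; see \cite{LX}, \cite{CS}.

\begin{prop}
\label{prop.H10}
An algorithm deciding whether $X(\A_\Q)^{\Br(X)}$ is empty, for smooth
geometrically connected affine varieties $X$ over $\Q$, would yield an algorithm
deciding whether a polynomial has a rational zero.
\end{prop}

\begin{proof}
Stratify the hypersurface according to which coordinates vanish, and refine the
stratification using principal open sets. We obtain smooth connected varieties,
each closed in some $\G_m^r$. Those which are not geometrically connected have no
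rational points. Let $X$ be one of the others, and let
$(x_v)\in X(\A_\Q)^{\Br(X)}$. For each coordinate $t$ on $\G_m^r$, orthogonality to
the cyclic algebras $(\chi,t)$, with $\chi\in H^1(\Q,\Q/\Z)$, shows that the id\`ele
$(t(x_v))$ lies in the kernel $\Q^*\cdot\R_{>0}$ of the Artin map. So $x_p$ is a
rational point for every prime $p$. Thus $X(\A_\Q)^{\Br(X)}\neq\emptyset$ if and
only if $X(\Q)\ne\emptyset$.
\end{proof}

\end{document}
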